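\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}

\title{A short construction of elementary totally disconnected,\\ locally compact groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a short proof of Pinto e Silva's theorem that each ordinal $\omega^n+2$ is the decomposition rank of a compactly generated elementary group. The main point is a lower bound for the rank of a restricted wreath product which asks only that the bottom group be compactly generated. With this bound, one construction of groups acting on trees can be iterated with no adjustment between the steps. A separate argument extends the theorem to $\alpha+2$ for every countable ordinal $\alpha$, which answers a question of Wesolek.
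\end{abstract}

\section{Introduction}

A totally disconnected, locally compact, second countable (t.d.l.c.s.c.) group is \emph{elementary} if it can be obtained from profinite and discrete groups by repeatedly forming extensions and increasing unions of open subgroups. Wesolek introduced these groups in \cite{Wes}. He attached to each of them a countable ordinal $\xi(G)$, the decomposition rank, and asked how large it can be.

\begin{question}[\cite{Wes}]\label{q:bound}
Are the decomposition ranks of elementary groups unbounded below $\omega_1$?
\end{question}

Groups of arbitrarily large finite rank appear in \cite{Wes}, with the observation that bi-infinite wreath products like those of Brin \cite{Brin} give rank $\omega+2$. Reid and Wesolek \cite[Section 9]{RW} describe examples of that rank as groups $E_X(G,U)$ acting on a tree with a fixed end. The best bound known to us is due to Pinto e Silva \cite{Sil}, who reached $\omega^\omega+1$ by proving the following conjecture of Reid, Smith and Wesolek.

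\begin{main}
For every $n\in\N$, some compactly generated elementary group has decomposition rank $\omega^n+2$.
\end{main}

The proof in \cite{Sil} iterates the tree construction and computes ranks by a formula for wreath products. That formula requires the bottom group to be normally generated by a compact open subgroup, and the top group to contain a transfinite chain of subgroups witnessing its rank. The chains are handled by a theory of residual height, built on structure theorems of Reid. The tree construction destroys normal generation, so the group must be repaired after every step. The repair uses the monolith, a wreath product with $A_5$ and a quotient by a compact normal subgroup, and the chain has to be carried through each operation.

Our proof keeps the tree construction and needs none of this machinery. We show in Theorem \ref{thm:wreath} that, for elementary groups $K$ and $L$ with $L$ compactly generated,
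\[
\xi(K)>2+\beta\quad\Longrightarrow\quad \xi\bigl(L\wr_V(K,K/U)\bigr)\geqslant\xi(L)+\beta ,
\]
whatever the compact open subgroups $U\leqslant K$ and $V\leqslant L$. In \cite[Subsection 3.3]{Sil}, commutators of a coordinate copy of $L$ with an element of $K$ are used to gain one unit of rank. The new observation is that this step can be repeated transfinitely: the commutators still have finite support and still generate $L$ in one coordinate, and nothing more is needed. Since the tree construction preserves compact generation, it can then be applied directly to its own output. Lower bounds are enough, because a minimality argument gives subgroups of all smaller ranks.

Section 2 recalls the only results on the rank that we quote: its recursive formula and its monotonicity. Section 3 builds the groups, and Section 4 proves the bound above and the Main Theorem. Section 5, which is not needed for the Main Theorem, continues the construction through limit ordinals and answers Question \ref{q:bound}.

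\begin{theorem}\label{thm:all}
For every countable ordinal $\alpha$, some compactly generated elementary group has decomposition rank $\alpha+2$.
\end{theorem}

\section{Background}

\subsection{Totally disconnected, locally compact groups}

Let $G$ be a t.d.l.c.s.c.\ group. We write $\U(G)$ for the set of its compact open subgroups. They have countable index, and by van Dantzig's theorem they form a basis of identity neighbourhoods. It follows that $G$ is an increasing union of a sequence of compactly generated open subgroups, and that $\overline{\langle Y\rangle}$ is compactly generated for every compact $Y\subseteq G$. We use without comment that a continuous surjective homomorphism of t.d.l.c.s.c.\ groups is open.

Let $L$ be a t.d.l.c.s.c.\ group, $V\in\U(L)$, and $X$ a countable set. The \textbf{local direct product} $\bigoplus_X(L,V)$ is the group of functions $b\colon X\to L$ with $b(x)\in V$ for all but finitely many $x$. For each finite $F\subseteq X$, the subgroup $L^F\times V^{X\setminus F}$ is open and carries the product topology. Thus a sequence converges to $b$ exactly when it converges to $b$ pointwise and lies in one of these subgroups.

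Now let $X=K/U$, where $K$ is a t.d.l.c.s.c.\ group and $U\in\U(K)$. The trivial coset is always denoted by $o$. The \textbf{restricted wreath product} is the t.d.l.c.s.c.\ group
\[
L\wr_V(K,X):=\bigoplus\nolimits_X(L,V)\rtimes K,\qquad (kbk^{-1})(x)=b(k^{-1}x),
\]
with the product topology. It is generated by $K$, by $V^X$ and by the copy of $L$ in the coordinate $o$. In particular, it is compactly generated if $K$ and $L$ are.

\subsection{Elementary groups}

\begin{defi}[\cite{Wes}]
The class of \textbf{elementary groups} is the smallest class of t.d.l.c.s.c.\ groups that contains the profinite and the discrete ones and is stable under extensions, closed subgroups, Hausdorff quotients and countable increasing unions of open subgroups.
\end{defi}

The local direct products and wreath products above are therefore elementary when $K$ and $L$ are. The \textbf{discrete residual} $\Res(G)$ is the intersection of the open normal subgroups of $G$. If $H\leqslant G$ is closed, then $\Res(H)\leqslant\Res(G)$, since an open normal subgroup of $G$ meets $H$ in an open normal subgroup.

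\begin{theorem}[{\cite[Lemma 4.12, Corollary 4.10, Theorem 4.19]{Wes}; see also \cite[Section 3]{RW}}]
The decomposition rank of elementary groups has the following properties.
\begin{enumerate}
\item[\textup{(R1)}] $\xi(\{1\})=1$. If $G\neq\{1\}$ is the union of an increasing sequence of compactly generated open subgroups $O_i$, then $\xi(G)=\bigl(\sup_i\xi(\Res(O_i))\bigr)+1$.
\item[\textup{(R2)}] If $H$ is a closed subgroup or a Hausdorff quotient of $G$, then $\xi(H)\leqslant\xi(G)$.
\end{enumerate}
\end{theorem}

By (R1), ranks are successor ordinals, profinite groups have rank at most $2$, and $\xi(G)=\xi(\Res(G))+1$ when $G$ is non-trivial and compactly generated. Another immediate consequence of (R1) is:
\begin{enumerate}
\item[(R3)] If $\xi(G)>\alpha+1$, then $G$ has a non-trivial compactly generated open subgroup $H$ with $\xi(\Res(H))>\alpha$.
\end{enumerate}

The next lemma is a weak form of \cite[Theorem 4.20]{Reid}, and is proved by the same kind of minimality argument.

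\begin{lemma}\label{lem:values}
An elementary group of rank greater than $\alpha+1$ has a compactly generated closed subgroup of rank $\alpha+2$.
\end{lemma}

\begin{proof}
Among the closed subgroups of rank greater than $\alpha+1$, choose $M$ of least rank. Take $H\leqslant M$ as in (R3). Then $\alpha<\xi(\Res(H))<\xi(H)\leqslant\xi(M)$. Minimality forces $\xi(\Res(H))=\alpha+1$, so $\xi(H)=\alpha+2$.
\end{proof}

\section{Building groups acting on a tree}

In this section $G$ is a compactly generated elementary group, $U\in\U(G)$ and $X=G/U$. We place all the iterated wreath powers of $G$ inside one compactly generated elementary group. The construction is a version of $E_X(G,U)$ from \cite{RW,Sil}; compare also \cite{Hall,LB}. We define elements by their local actions, so $G$ need not act faithfully on $X$.

\subsection{The tree and its labellings}

For $n\in\Z$, let $T_n$ be the set of sequences $v=(x_i)_{i<n}$ in $X$, indexed by the integers less than $n$, with $x_i=o$ for all but finitely many $i$. These are the \textbf{vertices of level $n$}, and $T:=\bigsqcup_n T_n$ is countable. We write $o_n\in T_n$ for the constant sequence, $v|i\in T_i$ for the truncation of $v$ to level $i\leqslant n$, and $vx\in T_{n+1}$ for the result of appending $x\in X$. Joining each $v$ to its children $vx$ makes $T$ a tree.

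Let $P$ be the topological space underlying $\bigoplus_T(G,U)$. Its points are the labellings $g=(g_v)_{v\in T}$ by elements of $G$ for which the set of \textbf{singularities} $S(g):=\{v: g_v\notin U\}$ is finite. For $g,h\in P$ and $v=(x_i)_{i<n}$, define
\begin{equation}\label{eq:law}
g.v:=(g_{v|i}\,x_i)_{i<n},\qquad (gh)_v:=g_{h.v}\,h_v .
\end{equation}
Since $U$ fixes $o$, we have $g.v\in T_n$. Note that $(g.v)|i=g.(v|i)$ and $g.(vx)=(g.v)(g_vx)$.

\begin{prop}
With this product, $P$ is a t.d.l.c.s.c.\ group, and $W:=U^T$ is a compact open subgroup.
\end{prop}

\begin{proof}
Let $g\in P$. If $m$ is smaller than the level of every singularity of $g$, then $g.o_m=o_m$. By induction on $n\geqslant m$, the map $v\mapsto g.v$ then permutes $\{v\in T_n: v|m=o_m\}$. Letting $m\to-\infty$ shows that it permutes each $T_n$.

From \eqref{eq:law} we get $(gh).v=g.(h.v)$, so $(gh)k$ and $g(hk)$ both have the label $g_{h.(k.v)}h_{k.v}k_v$ at $v$. The trivial labelling is an identity, and inverses are given by $(h^{-1})_{h.v}=h_v^{-1}$. Products and inverses lie in $P$ because
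\begin{equation}\label{eq:sing}
S(gh)\subseteq S(h)\cup h^{-1}.S(g),\qquad S(h^{-1})=h.S(h).
\end{equation}
Hence $P$ is a group, and the compact open set $W$ is a subgroup.

For continuity, suppose that $g^{(k)}\to g$ and $h^{(k)}\to h$, and fix $v\in T$. The singularities of all these elements lie in one finite set. So, outside a finite set of indices independent of $k$, the entries of $h^{(k)}.v$ equal $o$. As $X$ is discrete, $h^{(k)}.v=h.v$ for large $k$. Applying this to $h^{-1}.v$ gives $(h^{(k)})^{-1}.v=h^{-1}.v$ for large $k$. Therefore $g^{(k)}h^{(k)}\to gh$ and $(h^{(k)})^{-1}\to h^{-1}$ pointwise. By \eqref{eq:sing} their singularities stay in a finite set, so both sequences converge in $P$.
\end{proof}

\begin{prop}
The group $P$ is elementary.
\end{prop}

\begin{proof}
Let $P_n$ consist of the elements whose singularities all have level in $[-n,n]$. By \eqref{eq:sing} these are open subgroups, and $P$ is their increasing union. So it suffices to treat $P_n$.

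Let $N_j$ be the set of $g\in P_n$ with trivial labels on all levels less than $j$. Such elements fix every vertex of level at most $j$. By \eqref{eq:law}, $N_j$ is a closed normal subgroup of $P_n$, and $g\mapsto(g_v)_{v\in T_j}$ is a continuous homomorphism on $N_j$. This gives
\[
N_j/N_{j+1}\cong\bigoplus\nolimits_{T_j}(G,U)\qquad(-n\leqslant j\leqslant n).
\]
Moreover $N_{n+1}\leqslant W$ is profinite. So is $P_n/N_{-n}$, since each element of $P_n$ agrees with an element of $W$ on the levels less than $-n$. Thus $P_n$ has a finite series of closed normal subgroups with elementary factors.
\end{proof}

\subsection{The structure of $E(G,U)$}

Shifting indices by one gives a bijection $\tau$ of $T$ with $\tau(o_n)=o_{n+1}$ and $\tau(vx)=\tau(v)x$. The formulas \eqref{eq:law} are invariant under this shift. We can therefore form the elementary group $P\rtimes\langle t\rangle$, where $\langle t\rangle\cong\Z$ acts by $(tgt^{-1})_{\tau(v)}=g_v$.

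For $n\geqslant1$, let $D_n$ be the set of vertices $o_0w$, where $w$ is a possibly empty word over $X$ of length less than $n$. Let $Q_n$ be the set of $g\in P$ with trivial labels outside $D_n$. These elements fix $o_0$ and preserve $D_n$, so $Q_n$ is a closed subgroup. We identify $Q_1$ with $G$ by the label at $o_0$.

\begin{defi}
We set $E(G,U):=\langle Q_1,W,t\rangle\leqslant P\rtimes\langle t\rangle$.
\end{defi}

This subgroup is open, hence elementary, and it is compactly generated by its definition.

\begin{lemma}\label{lem:powers}
For each $n\geqslant1$ we have $Q_{n+1}\cong Q_n\wr_{Q_n\cap W}(G,X)$. Each $Q_n$ is compactly generated and is contained in $E(G,U)$.
\end{lemma}

\begin{proof}
The map $g\mapsto g_{o_0}$ is a continuous retraction of $Q_{n+1}$ onto $Q_1=G$. An element $g$ of its kernel fixes every child $o_0x$. Define $g^x\in Q_n$ by $(g^x)_{o_0w}=g_{o_0xw}$. By \eqref{eq:law}, the map $g\mapsto(g^x)_{x\in X}$ is an isomorphism of topological groups from the kernel onto $\bigoplus_X(Q_n,Q_n\cap W)$, and $(kgk^{-1})^{kx}=g^x$ for $k\in G$. This proves the first assertion.

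The copy of $Q_n$ in the coordinate $o$ is $tQ_nt^{-1}$. Hence $Q_{n+1}=\langle Q_1,\ Q_{n+1}\cap W,\ tQ_nt^{-1}\rangle$, and the second assertion follows by induction.
\end{proof}

\section{Wreath products and rank}

\subsection{A lower bound}

Let $K$ and $L$ be elementary groups with $L$ compactly generated. Fix $U\in\U(K)$ and $V\in\U(L)$, and put $X=K/U$ and $B=\bigoplus_X(L,V)$, so that $L\wr_V(K,X)=B\rtimes K$.

\begin{defi}
A closed subgroup $M\leqslant B\rtimes K$ is \textbf{full} if there are a compact set $\Sigma\subseteq M\cap B$ and a finite set $F\subseteq X$ such that every $\sigma\in\Sigma$ is trivial outside $F$, and $\{\sigma(o):\sigma\in\Sigma\}$ generates $L$.
\end{defi}

The whole wreath product is full: place a compact generating set of $L$ in the coordinate $o$.

\begin{lemma}\label{lem:step}
Let $M$ be a full subgroup.
\begin{enumerate}
\item[\textup{(1)}] We have $\xi(M)\geqslant\xi(L)$.
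\item[\textup{(2)}] Let $H\leqslant M\cap K$ be closed and compactly generated, with $\Res(H)$ not compact. Then there is a full subgroup $M'$ with $\Res(H)\leqslant M'$ and $\xi(M')<\xi(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Evaluation at $o$ maps $M\cap B$ onto $L$, so (R2) applies.

(2) Take $\Sigma$ and $F$ as in the definition, and put $N:=\overline{\langle H,\Sigma\rangle}\leqslant M$ and $M':=\Res(N)$. Then $\Res(H)\leqslant M'$. As $N$ is non-trivial and compactly generated, $\xi(M')<\xi(N)\leqslant\xi(M)$.

It remains to see that $M'$ is full. The set $\{k\in K: k^{-1}o\in F\}$ is a finite union of right cosets of $U$, so it is compact. Since $\Res(H)$ is closed and not compact, there is $r\in\Res(H)$ with $r^{-1}o\notin F$. Consider the compact set
\[
\Sigma':=\{\sigma r\sigma^{-1}r^{-1}:\sigma\in\Sigma\}\subseteq B .
\]
It lies in $M'$, because $r\in M'$ and $M'$ is normal in $N$. Its elements are trivial outside $F\cup rF$. Finally,
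\[
(\sigma r\sigma^{-1}r^{-1})(o)=\sigma(o)\,\sigma(r^{-1}o)^{-1}=\sigma(o),
\]
so their values at $o$ generate $L$.
\end{proof}

\begin{theorem}\label{thm:wreath}
If $\beta$ is an ordinal with $\xi(K)>2+\beta$, then $\xi(L\wr_V(K,X))\geqslant\xi(L)+\beta$.
\end{theorem}

\begin{proof}
We show by induction on $\beta$ that every full subgroup $M$ with $\xi(M\cap K)>2+\beta$ satisfies $\xi(M)\geqslant\xi(L)+\beta$. The case $\beta=0$ is Lemma \ref{lem:step}(1), and the limit case follows by taking suprema.

Let $\beta=\gamma+1$. By (R3), $M\cap K$ has a compactly generated open subgroup $H$ with $\xi(\Res(H))>2+\gamma$. In particular, $\Res(H)$ is not compact. Take $M'$ from Lemma \ref{lem:step}(2). Then $\xi(M'\cap K)\geqslant\xi(\Res(H))>2+\gamma$, so the induction hypothesis gives $\xi(M)>\xi(M')\geqslant\xi(L)+\gamma$.
\end{proof}

\begin{coro}\label{cor:jump}
Let $G$ be a compactly generated elementary group with $\xi(G)>2+\beta$, and let $U\in\U(G)$. Then $\xi(E(G,U))\geqslant\xi(G)+\beta\cdot\omega$.
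\end{coro}

\begin{proof}
Lemma \ref{lem:powers} and Theorem \ref{thm:wreath} give $\xi(Q_{n+1})\geqslant\xi(Q_n)+\beta$. Hence $\xi(E(G,U))\geqslant\xi(Q_{n+1})\geqslant\xi(G)+\beta\cdot n$ for all $n$.
\end{proof}

\subsection{Building groups of a given rank}

\begin{proof}[Proof of the Main Theorem]
We construct compactly generated elementary groups $\Gamma_n$ with $\xi(\Gamma_n)>2+\omega^n$.

Let $A=\Q_2\rtimes\Z$, where the generator of $\Z$ acts as multiplication by $2$. This group is compactly generated and elementary. Its discrete residual is $\Q_2$, which is not compact and has rank $2$, so $\xi(A)=3$. Put $\Gamma_0:=A\wr_{\Z_2}(A,A/\Z_2)$. The two parts of Lemma \ref{lem:step}, with $M=\Gamma_0$ and $H$ the top copy of $A$, give $\xi(\Gamma_0)>\xi(M')\geqslant3=2+\omega^0$.

Given $\Gamma_n$, choose any $U_n\in\U(\Gamma_n)$ and put $\Gamma_{n+1}:=E(\Gamma_n,U_n)$. By Corollary \ref{cor:jump},
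\[
\xi(\Gamma_{n+1})\geqslant\omega^n\cdot\omega=\omega^{n+1}=2+\omega^{n+1}.
\]
The inequality is strict because ranks are successor ordinals. This completes the construction.

In particular $\xi(\Gamma_{n+1})>\omega^n+1$. By Lemma \ref{lem:values}, $\Gamma_{n+1}$ has a compactly generated closed subgroup of rank exactly $\omega^n+2$.
\end{proof}

The same lemma gives compactly generated subgroups of the $\Gamma_n$ of rank $\alpha+2$ for every $\alpha<\omega^\omega$.

\section{Last comments}

To go beyond $\omega^\omega$ we must recover compact generation after a limit step. For elementary amenable groups this is done with wreath product embeddings in the style of B.~H.\ and H.~Neumann \cite{NN}; see \cite{OO,WW}. Caprace and Cornulier \cite{CC} showed that a t.d.l.c.s.c.\ group need not embed in a compactly generated one, although a wreath product gives such an embedding when the group has a compact open normal subgroup. We will see that it is enough for the group to be generated by a compact set and the normalizer of a compact open subgroup. Our construction keeps this property through limits, because the new generator $t$ normalizes $W$.

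\subsection{Covers}

\begin{defi}
A \textbf{pair} $(G,U)$ consists of an elementary group $G$ and a subgroup $U\in\U(G)$. It is \textbf{tame} if $G=\langle Y,N_G(U)\rangle$ for some compact set $Y$. A pair $(G',U')$ \textbf{covers} $(G,U)$ if there are an open subgroup $O\leqslant G'$ and a continuous surjective homomorphism $p\colon O\to G$ such that
\[
p^{-1}(U)=U'\qquad\text{and}\qquad G'=\langle O,N_{G'}(U')\rangle .
\]
\end{defi}

For a cover, (R2) gives $\xi(G')\geqslant\xi(G)$. Preimages of compact sets under $p$ are compact, and $p^{-1}(N_G(U))$ contains $\ker p$ and normalizes $U'$. Hence, for any $Y\subseteq G$,
\[
G=\langle Y,N_G(U)\rangle\quad\Longrightarrow\quad G'=\langle p^{-1}(Y),N_{G'}(U')\rangle .
\]
Taking $Y$ compact shows that a cover of a tame pair is tame. Taking $Y$ to be the open subgroup by which $(G,U)$ covers a third pair, and composing the two homomorphisms, shows that covering is transitive.

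\begin{lemma}\label{lem:Ecover}
If $(G,U)$ is a pair with $G$ compactly generated, then $(E(G,U),W)$ covers it.
\end{lemma}

\begin{proof}
Let $O=\{g\in P: S(g)\subseteq\{o_0\}\}$. Since $U$ fixes $o$, every element of $O$ fixes $o_0$. By \eqref{eq:law} and \eqref{eq:sing}, $O$ is an open subgroup and $p(g):=g_{o_0}$ is a continuous homomorphism with $p^{-1}(U)=W$. It maps $Q_1$ onto $G$, so $O=Q_1W$. Thus $E(G,U)=\langle O,t\rangle$, and $t$ normalizes $W=U^T$.
\end{proof}

\begin{lemma}\label{lem:cg}
Every tame pair $(G,U)$ has a cover $(G',U')$ with $G'$ compactly generated.
\end{lemma}

\begin{proof}
Write $G=\langle Y,N_G(U)\rangle$ with $Y$ compact, and $N_G(U)=\bigcup_{i\in\Z}a_iU$, allowing repetitions. Put $I=\Z^2$, $B=\bigoplus_I(G,U)$ and $U'=U^I$. Define $f\in G^I$ by $f(i,j)=a_i$ for $j\geqslant0$ and $f(i,j)=1$ for $j<0$. Let $s\in\Sym(I)$ be the translation $(i,j)\mapsto(i+1,j)$. Let $r\in\Sym(I)$ send $(0,j)$ to $(0,j+1)$ and fix all other points.

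In the abstract group $G^I\rtimes\Sym(I)$, each of $f,r,s$ normalizes $B$ and $U'$. Each acts on $U'$, hence on $B$, by a homeomorphism. So $G':=B\langle f,r,s\rangle$ has a group topology in which $B$ is an open normal subgroup of countable index. In particular, $G'$ is elementary.

The permutation $r_i=s^irs^{-i}$ shifts the $i$-th column only. Therefore $fr_if^{-1}r_i^{-1}$ is the function with value $a_i$ at $(i,0)$ and value $1$ elsewhere. Consider the subgroup generated by $U'$, $f$, $r$, $s$ and the copy of $Y$ in the coordinate $(0,0)$. Since $\langle r,s\rangle$ is transitive on $I$, this subgroup contains $Y$, $U$ and all the $a_i$ in every coordinate. It thus contains $B$ and equals $G'$. So $G'$ is compactly generated.

For the cover, take $O=G\times U^{I\setminus\{(0,0)\}}$ and let $p$ be evaluation at $(0,0)$. We have just shown that $G'=\langle O,f,r,s\rangle$.
\end{proof}

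\begin{lemma}\label{lem:limit}
If $(G_{n+1},U_{n+1})$ covers $(G_n,U_n)$ for every $n\in\N$, then some pair covers all the $(G_n,U_n)$.
\end{lemma}

\begin{proof}
Let $p_n\colon O_{n+1}\to G_n$ be the given homomorphisms, with $O_{n+1}\leqslant G_{n+1}$. Form the inverse limits
\[
H_n:=\Bigl\{(g_m)_{m\geqslant n}\in G_n\times\prod_{m>n}O_m\ :\ p_m(g_{m+1})=g_m\text{ for all }m\geqslant n\Bigr\}.
\]
The first projection $q_n\colon H_n\to G_n$ is onto, and $q_n^{-1}(U_n)=H_n\cap\prod_{m\geqslant n}U_m$ is compact and open. Hence $H_n$ is a t.d.l.c.s.c.\ group. It is elementary, since $\ker q_n$ is profinite.

Deleting the first coordinate identifies $H_n$ with the open subgroup $q_{n+1}^{-1}(O_{n+1})$ of $H_{n+1}$. Under these identifications, all the $q_n^{-1}(U_n)$ become one subgroup $U'$. The increasing union $G':=\bigcup_nH_n$, in which each $H_n$ is declared open, is elementary. Pulling back the equation $G_{n+1}=\langle O_{n+1},N_{G_{n+1}}(U_{n+1})\rangle$ by $q_{n+1}$ gives $H_{n+1}\leqslant\langle H_n,N_{G'}(U')\rangle$. So $G'=\langle H_n,N_{G'}(U')\rangle$ for every $n$, and $(G',U')$ covers $(G_n,U_n)$ by means of $q_n$.
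\end{proof}

\subsection{Reaching every countable rank}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\mathcal{C}$ be the class of tame pairs $(G,U)$ with $\xi(G)>3$. It contains every cover of each of its members, and it is non-empty because $\Gamma_0$ is compactly generated. We show by induction on $\alpha<\omega_1$ that every pair in $\mathcal{C}$ has a cover of rank at least $\alpha$. For $\alpha=0$, the pair covers itself.

To pass from $\alpha$ to $\alpha+1$, take a cover $(G',U')$ of rank at least $\alpha$. By Lemma \ref{lem:cg} and transitivity, we may assume that $G'$ is compactly generated. Then $E(G',U')$ gives a further cover by Lemma \ref{lem:Ecover}, and its rank exceeds $\xi(G')$ by Corollary \ref{cor:jump} with $\beta=1$.

If $\alpha$ is a limit ordinal, write $\alpha=\sup_n\alpha_n$ with $\alpha_n<\alpha$. Starting from the given pair $(G_0,U_0)$, use the induction hypothesis to choose a cover $(G_{n+1},U_{n+1})$ of $(G_n,U_n)$ of rank at least $\alpha_n$. The pair given by Lemma \ref{lem:limit} covers all of these, so it has rank at least $\alpha$.

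The ranks of elementary groups are thus unbounded below $\omega_1$, and Lemma \ref{lem:values} gives the theorem.
\end{proof}

Passing to discrete residuals, we see that the ranks of elementary groups are exactly the countable successor ordinals. It is pointed out in \cite{Sil} that unboundedness has the following consequence, which answers a question of Gao and Xuan \cite{GX}.

\begin{coro}
No t.d.l.c.s.c.\ group has every t.d.l.c.s.c.\ group as a Hausdorff quotient.
\end{coro}

\begin{proof}
By \cite[Theorem 1.5]{Wes}, a t.d.l.c.s.c.\ group $G$ has a smallest closed normal subgroup $N$ with $G/N$ elementary. By (R2), every elementary quotient of $G$ has rank at most $\xi(G/N)$. Theorem \ref{thm:all} provides an elementary group of larger rank.
\end{proof}

\end{document}
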